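\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\eps{\varepsilon}
\def\vphi{\varphi}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\EX{\mathbf E}
\def\EQ{\mathbb E_Q}
\def\na{\nabla}
\def\pa{\partial}
\def\Con{\mathcal C}
\def\Ri{\mathcal R}
\def\qed{\hfill$\square$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Random Homogenization of Rough Fractional Obstacles:\\ the Area--Load Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The obstacle problem for $(-\Delta)^{1/2}$ above an isotropic Gaussian field describes an elastic body pressed on a rough surface. We prove that, until it saturates, the density of the contact set is comparable to the load divided by the root mean square slope, with constants that depend only on the dimension. We also prove the conflicting formulas of Bush--Gibson--Thomas and of Persson, each in its own limit.
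\end{abstract}

\section{Introduction}
Let $n\geq2$, let $\psi:\RR^n\to\RR$ be smooth with $\psi(x)\leq -c|x|$ for large $|x|$, and let $\vphi$ be a stationary random field on $\RR^n$. We write $L=(-\Delta)^{1/2}$ and consider the solution $v^\eps$, vanishing at infinity, of
\begin{equation}\label{eq:macro}
\left\{
\begin{array}{ll}
v^\eps\geq \psi^\eps:=\psi+\eps\vphi(\cdot/\eps) & \mbox{ in } \RR^n\\[4pt]
Lv^\eps\geq0 & \mbox{ in } \RR^n\\[4pt]
Lv^\eps=0 & \mbox{ in } \{v^\eps>\psi^\eps\}.
\end{array}\right.
\end{equation}
As $\eps\to0$, the function $v^\eps$ converges to the solution $v^0$ with obstacle $\psi$. The contact set $K^\eps=\{v^\eps=\psi^\eps\}$, however, breaks into many small pieces and fills only a fraction of $\{v^0=\psi\}$. Our aim is to determine this fraction. It is governed by the cell problem
\begin{equation}\label{eq:cell}
u\geq\vphi,\qquad p:=\alpha+Lu\geq0,\qquad p\,(u-\vphi)=0\qquad\mbox{ in }\RR^n,
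\end{equation}
where $\alpha>0$ is a constant. We call $p$ the pressure and its mean $\alpha$ the load, and we denote by $A(\alpha)$ the density of the contact set $K=\{u=\vphi\}$.

Oscillating obstacles are well understood when they consist of small, sparse pieces. For the Laplacian this goes back to D.~Cioranescu and F.~Murat \cite{CiM}. The fractional random problem was solved by L.~Caffarelli and A.~Mellet \cite{CM}, whose geometric hypotheses were relaxed by M.~Focardi \cite{Fo} and recently by F.~Deangelis, M.~Focardi and C.~Zeppieri \cite{DFZ}. In these works the capacities of the pieces add up in the limit. The proof in \cite{CM}, which follows the method of \cite{CSW}, rests on the density of the contact set in a problem of the type (\ref{eq:cell}), but only needs to know whether that density vanishes.

Here the obstacle may oscillate at any number of scales. Its summits screen one another, and the geometry of $K$ is part of the unknown. We prove that for isotropic Gaussian obstacles only one feature of the spectrum matters, up to constants:
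\begin{equation}\label{eq:law}
c_n\,\frac{\alpha}{\alpha+\sigma}\;\leq\; A(\alpha)\;\leq\; C_n\,\frac{\alpha}{\alpha+\sigma}\qquad\mbox{for all }\alpha>0,\qquad \sigma^2=\EE|\na\vphi(0)|^2 .
\end{equation}
We first explain where this law comes from, and then describe the two formulations of (\ref{eq:cell}) that we use.

\subsection{An elastic contact problem}
For $n=2$, (\ref{eq:cell}) describes the frictionless contact of an elastic half-space of modulus $E^*$ with a rigid surface $\vphi$. The physical pressure is $E^*p/2$. The classical explanation of Amontons' law of friction \cite{BT} is that friction is proportional to the true area of contact, and this area to the load. The second statement is false for one elastic summit, where Hertz's solution gives the power $2/3$. J.~Archard \cite{Ar}, and J.~Greenwood and J.~Williamson \cite{GW}, argued that roughness restores the power $1$.

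There are two quantitative predictions. Treating the summits as independent Hertzian contacts, A.~Bush, R.~Gibson and T.~Thomas \cite{BGT} found
\begin{equation}\label{eq:bgt}
A(\alpha)\sim\sqrt{\pi/2}\;\alpha/\sigma\qquad\mbox{ as }\alpha\to0 .
\end{equation}
Postulating that the pressure diffuses as finer scales are resolved, B.~Persson \cite{Pe} found
\begin{equation}\label{eq:persson}
A(\alpha)={\rm erf}\big(\alpha/(\sqrt2\,\sigma)\big)\sim\sqrt{2/\pi}\;\alpha/\sigma .
\end{equation}
Neither derivation solves (\ref{eq:cell}). For broad spectra, models of independent summits are linear only at extremely small loads \cite{CB}, and the diffusion picture is exact only in full contact \cite{MG}. The evidence for a linear law over the whole range comes from simulations, which typically give slopes between the two predictions; see \cite{HPMR,YAM,Mu}.

To our knowledge, neither inequality in (\ref{eq:law}) had been proved, and neither (\ref{eq:bgt}) nor (\ref{eq:persson}) had been derived from (\ref{eq:cell}). The closest rigorous results that we know are those of Ya.~Sinai \cite{Sin} and G.~Molchan \cite{Mo} on the dimension of the set where a random function of one variable touches its convex envelope.

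\subsection{The extension problem}
We have $Lf(x)={\rm p.v.}\int(f(x)-f(x+z))\,\nu(z)\,dz$, where $\nu(z)$ is a multiple of $|z|^{-n-1}$. The fundamental solution $G$ of $L$ is a multiple of $|x|^{1-n}$.

If $u$ solves (\ref{eq:cell}), then $W(x,y)=e^{-|y|L}u(x)-\alpha|y|$ solves the Signorini problem: it is continuous and superharmonic in $\RR^{n+1}$, lies above $\vphi$ on $\{y=0\}$, and is harmonic away from the points of contact. Any solution of that problem in a ball $B_2\subset\RR^{n+1}$ satisfies (see \cite{AC,CSS})
\begin{equation}\label{eq:reg}
\|W\|_{C^{1,1/2}(B_1\cap\{y\geq0\})}\leq C\big(\|W\|_{L^\infty(B_2)}+\|\vphi\|_{C^3(B_2\cap\{y=0\})}\big).
\end{equation}
This also applies to (\ref{eq:macro}), for which we refer to \cite{Si}.

\subsection{Optimal stopping formulation}
Let $\Lambda(x)=\log(2+|x|)$, and let $\Omega$ be the vector space of smooth functions which, together with each of their derivatives, are $O(\Lambda)$. Let $X_t$ be the Cauchy process started at $0$, with generator $-L$ and expectation $\EX$. For $\vphi\in\Omega$ we set
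\begin{equation}\label{eq:stop}
u(x)=\sup_\tau\,\EX\big[\vphi(x+X_\tau)-\alpha\tau\big],
\end{equation}
where $\tau$ runs over integrable stopping times. We write $u[\vphi]$, $p[\vphi]$, or $u_\alpha$, $K_\alpha$, when the dependence matters. The following facts are proved in Appendix \ref{app:basic}.

\begin{lemma}\label{lem:basic}
Let $N=1+\sup\,(|\vphi|+|\na\vphi|+|\na^2\vphi|)/\Lambda$.

\noindent(i) The function $u$ is the only $C^{1,1/2}_{\rm loc}$ solution of (\ref{eq:cell}) with logarithmic growth. The pressure is continuous, and $|u|+|\na u|+p\leq C(n,\alpha)N^2\Lambda$.

\noindent(ii) For $x\in K$ we have $\na u(x)=\na\vphi(x)$ and
\begin{equation}\label{eq:p}
p(x)=\alpha+L\vphi(x)-\int(u-\vphi)(x+z)\,\nu(z)\,dz .
\end{equation}
(iii) The time $\tau=\inf\{t\,;\,\int_0^t1_K(x+X_s)\,ds>0\}$ is integrable and optimal in (\ref{eq:stop}), and $x+X_\tau\in K$.
\end{lemma}

The results are stated in Section \ref{sec:main}. Section \ref{sec:thm} reduces the main theorem to two estimates on the pressure, which are proved in Sections \ref{sec:low} and \ref{sec:up}. Section \ref{sec:limits} treats (\ref{eq:bgt}) and (\ref{eq:persson}).

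\section{Assumptions and Main result}\label{sec:main}
\subsection{The obstacle $\vphi$}
{\bf Assumption 1:} {\it The field $\vphi$ is centered, stationary and Gaussian, with
$$\EE[\vphi(0)\vphi(x)]=\int\cos(q\cdot x)\,dS(q),$$
where $S\neq0$ is a symmetric measure with finite moments of all orders and $S(\{0\})=0$.}
\medskip

The law $\PP$ of $\vphi$ is then carried by $\Omega$, and $N$ has moments of all orders. This smoothness is only qualitative. The one moment that enters (\ref{eq:law}) is $\sigma^2=\int|q|^2dS$.
\medskip

\noindent{\bf Assumption 2:} {\it The measure $S$ is invariant under rotations.}
\medskip

In particular $S$ has no atoms, so $\vphi$ is ergodic. We split $\sigma^2$ into octaves:
$$O_j=\{2^{-j-2}<|q|\leq2^{-j-1}\},\qquad \sigma_j^2=\int_{O_j}|q|^2\,dS,\qquad j\in\ZZ .$$
Finally we define
$$\Con=\{\vphi\in\Omega\,;\,u(0)=\vphi(0)\},\qquad A(\alpha)=\PP(\Con),\qquad A(0)=0 .$$
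A stationary field written without argument is evaluated at the origin. Stationarity gives $\EE\,Lu=0$, so $\EE p=\alpha$. Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on $n$.

\subsection{Main result}
\begin{theorem}\label{thm:1}
Let $n\geq2$ and let Assumptions {\bf 1} and {\bf 2} hold.

\noindent(i) The inequalities (\ref{eq:law}) hold for all $\alpha>0$, with positive constants that depend only on $n$.

\noindent(ii) Almost surely, for every $\psi$ as in (\ref{eq:macro}), the indicator function of $K^\eps$ converges to $A(Lv^0)$ in $L^\infty(\RR^n)$ weak-$*$, and $|K^\eps|\to\int A(Lv^0)\,dx$.
\end{theorem}

The true area of contact is therefore determined by the total load, up to constants, whatever the shape of the body and the apparent area of contact:

\begin{corollary}
If $Lv^0\leq\sigma$ and $F=\int Lv^0\,dx$, then almost surely
$$cF/\sigma\leq\lim_{\eps\to0}|K^\eps|\leq CF/\sigma .$$
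\end{corollary}

Our second theorem identifies the regimes in which the two classical formulas are exact.

\begin{theorem}\label{thm:2}
Let $n\geq2$ and let Assumptions {\bf 1} and {\bf 2} hold.

\noindent(i) Along any sequence of spectra with $\max_j\sigma_j/\sigma\to0$,
$$\sup_{\alpha>0}\big|A(\alpha)-{\rm erf}\big(\alpha/(\sqrt2\,\sigma)\big)\big|\longrightarrow0 .$$
(ii) For every fixed spectrum,
$$\lim_{\alpha\to0}\frac{\sigma A(\alpha)}{\alpha}=\sqrt{\frac2{n-1}}\;\frac{\Gamma(\frac{n+1}2)}{\Gamma(\frac n2)} ,$$
which equals $\sqrt{\pi/2}$ when $n=2$.
\end{theorem}

In particular, for $n=2$ no single function of $\alpha/\sigma$ gives $A$ for all spectra, so (\ref{eq:law}) cannot be improved to an identity.

Theorem \ref{thm:1} expresses that the typical pressure at a point of contact is of order $\sigma$, however small the load. We deduce it from two propositions.

\begin{proposition}\label{prop:low}
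Under Assumptions {\bf 1} and {\bf 2}, $\ \EE p^2\geq c\,\alpha\sigma$.
\end{proposition}

\begin{proposition}\label{prop:up}
Under Assumption {\bf 1}, $\ \EE[p\,|\,\Con]\leq C(\alpha+\sigma)$.
\end{proposition}

\subsection{Examples and related problems}
The standard model of a rough surface is self-affine:
$$dS=|q|^{-n-2H}\,1_{\{1\leq|q|\leq\zeta\}}\,dq,\qquad \zeta\geq2 .$$
For $0<H<1$, Theorem \ref{thm:1} shows that $A(\alpha)$ is comparable to $\min(1,\alpha\zeta^{H-1})$, uniformly in $\alpha$ and $\zeta$. This is the dependence on the magnification $\zeta$ predicted in \cite{Pe}. For $H=1$ and $n=2$, Theorem \ref{thm:2} gives (\ref{eq:persson}) as $\zeta\to\infty$ with $\alpha/\sigma$ fixed, and (\ref{eq:bgt}) as $\alpha\to0$ with $\zeta$ fixed. The two limits do not commute.

The lower bound in (\ref{eq:law}) does not require isotropy. We do not determine the best constants, and we make no claim about other powers of the Laplacian.

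\section{Proof of Theorem \ref{thm:1}}\label{sec:thm}
\subsection{Convexity}
Let $\mathcal H$ be the closed linear span of the variables $\vphi(x)$ in $L^2(\PP)$. For $\ell\in\mathcal H$, the function $h(x)=\EE[\ell\vphi(x)]$ is bounded with all its derivatives, and the Cameron--Martin formula reads
\begin{equation}\label{eq:CM}
\EE f(\vphi+th)=\EE\big[f(\vphi)\,e^{t\ell-t^2\EE\ell^2/2}\big].
\end{equation}
We also use two classical facts on log-concavity. If $f(\vphi,t)\geq0$ is jointly log-concave, its integral in $\vphi$ against a Gaussian measure is log-concave in $t$ (Pr\'ekopa--Borell, see \cite{Bor,Bo}). If a probability density on $\RR$ is $e^{-t^2/2}$ times a log-concave function, its variance is at most $1$ (Brascamp--Lieb \cite{BL}).

The surface seen from a point chosen according to the pressure has the law
$$dQ=\alpha^{-1}p(0)\,d\PP .$$
Since $\EE p=\alpha$, we have $A(\alpha)>0$, and we set $\bar p=\EE[p\,|\,\Con]=\alpha/A(\alpha)$.

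\begin{lemma}\label{lem:convex}
(i) $A$ is nondecreasing and continuous on $(0,\infty)$.

\noindent(ii) For all integers $m\geq1$ and all $\delta>0$,
$$A\bar p^{\,m}\leq\EE p^m\leq m!\,A\bar p^{\,m},\qquad \PP(p<\delta\bar p\,|\,\Con)\leq\delta .$$
(iii) For every $\ell\in\mathcal H$, ${\rm Var}_Q(\ell)\leq\EE\ell^2$.
\end{lemma}

\noindent{\bf Proof:} By (\ref{eq:stop}), the nonnegative function $(u-\vphi)(x)$ is convex in $(\vphi,\alpha)$ and nonincreasing in $\alpha$. Hence $\{(\vphi,\alpha)\,;\,u(0)=\vphi(0)\}$ is convex and $A$ is log-concave. This gives (i).

By (\ref{eq:p}), $p(0)$ is a concave function of $\vphi$ on the convex set $\Con$. So $T(t)=\PP(p\geq t\,|\,\Con)$ is log-concave on $[0,\infty)$. As $T(0)=1$, we get $T(s+t)\leq T(s)T(t)$. Therefore
$$\frac{\EE[p^m|\,\Con]}{m!}=\int_{\RR_+^m}T(t_1+\dots+t_m)\,dt\leq\bar p^{\,m},\qquad
\bar p=\int_0^\infty T\leq\delta\bar p\sum_{i\geq0}T(\delta\bar p)^i .$$
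Together with Jensen's inequality, this proves (ii).

For (iii), assume $\EE\ell^2=1$ and write $\vphi=\ell h+\vphi^\perp$, with $\vphi^\perp$ independent of $\ell$. Under $Q$, the density of $\ell$ is proportional to $e^{-t^2/2}\,\EE\,p[th+\vphi^\perp](0)$. The second factor is log-concave, because $p(0)$ is log-concave on all of $\Omega$. \qed

\noindent{\bf Proof of Theorem \ref{thm:1} (i):} Proposition \ref{prop:up} is the lower bound for $A$. Proposition \ref{prop:low} and Lemma \ref{lem:convex} (ii) give $c\alpha\sigma\leq\EE p^2\leq2\alpha^2/A$. Since also $A\leq1$, the upper bound follows. \qed

\subsection{Convergence of the contact sets}
We now prove part (ii). By part (i), $A$ is continuous at $0$ as well. We fix $\vphi\in\Omega$ such that $1_{\eps K_\alpha}\rightharpoonup A(\alpha)$ for all rational $\alpha>0$. This holds almost surely by the ergodic theorem, and it extends to all $\alpha>0$ by monotonicity.

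For small $\eps$, the obstacles $\psi^\eps$ are negative outside a fixed ball, which therefore contains $K^\eps$. They converge uniformly on that ball, so $v^\eps\to v^0$ uniformly on $\RR^n$ by the comparison principle. Near a point where $v^0>\psi$, we have $Lv^0=0$ and there is eventually no contact.

Let now $v^0(x_0)=\psi(x_0)$, $\alpha=Lv^0(x_0)$ and $\delta>0$. It suffices to show that, in a ball around $x_0$ and for small $\eps$,
\begin{equation}\label{eq:sandwich}K^\eps\subset\eps K_{\alpha+\delta},\qquad\mbox{ and }\qquad \eps K_{\alpha-\delta}\subset K^\eps\ \mbox{ if }\delta<\alpha .
\end{equation}
Indeed, any weak limit of $1_{K^\eps}$ is then equal to $A(Lv^0)$ at its Lebesgue points.

Let $\chi$ be a standard cut-off, equal to $1$ on $B_\rho(x_0)$ and supported in $B_{2\rho}(x_0)$. Set $\widetilde\psi=v^0-\chi(v^0-\psi)$. The function $v^0-\psi$ is $C^{1,1/2}$ and vanishes at $x_0$ with its gradient, so $|L\widetilde\psi-Lv^0|=O(\rho^{1/2})$. We fix $\rho$ so that $|L\widetilde\psi-\alpha|\leq\delta/2$ in $B_\rho(x_0)$. In this ball, $z^\eps=v^\eps-\widetilde\psi$ solves
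$$\min\big\{Lz^\eps+L\widetilde\psi,\ z^\eps-\eps\vphi(\cdot/\eps)\big\}=0,$$
and $z^\eps\geq-o(1)$ on $\RR^n$. Choose a smooth $b\geq0$ which vanishes on $B_{\rho/2}(x_0)$, is a positive multiple of $\Lambda$ near infinity, is positive outside $B_{3\rho/4}(x_0)$, and satisfies $|Lb|\leq\delta/4$ in $B_\rho(x_0)$.

By Lemma \ref{lem:basic} (i), $d=\eps u_{\alpha+\delta}(\cdot/\eps)-z^\eps-b$ is negative outside $B_\rho(x_0)$ for small $\eps$. At a positive maximum of $d$, the function $u_{\alpha+\delta}$ would be strictly above its obstacle, and we would get
$$0\leq Ld\leq-(\alpha+\delta)+(\alpha+\delta/2)+\delta/4<0 .$$
Thus $d\leq0$, which gives the first inclusion in $B_{\rho/2}(x_0)$.

If $\alpha>0$, then $v^0=\psi$ near $x_0$, so for small $\rho$ we have $z^\eps=o(1)$ uniformly. The same argument applied to $z^\eps-\eps u_{\alpha-\delta}(\cdot/\eps)-b$ gives the second inclusion. \qed

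\section{Proof of Proposition \ref{prop:low}}\label{sec:low}
\subsection{Notations and scheme of the proof}
Let $\theta=\EQ p=\EE p^2/\alpha$. We must show that $\sigma\leq C\theta$.

By Lemma \ref{lem:convex} (iii), the surface under $Q$ is a deterministic summit plus fluctuations no larger than the original ones. We compute this summit in terms of the stiffness of the contact set. A low pressure makes the contact stiff, and so makes the summit sharp. On the other hand, a sharp summit cannot spread its pressure over a large set. The entropy of the pressure allows us to compare the two effects octave by octave, without loss in the sum.

For a symmetric Borel set $B$, we denote by $\vphi_B$ the part of $\vphi$ with frequencies in $B$. We write $\gamma_r$ for the centered Gaussian density with covariance $r^2I$, and
$$p_r=\gamma_r*p,\qquad G_r(z)=G(z)\,e^{-|z|^2/2r^2}.$$
Because $n\geq2$, averaging over the unit sphere gives
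\begin{equation}\label{eq:sphere}
\mathop{\rm avg}_{|e|=1}\big(1-\cos(e\cdot z)\big)\geq c\min(1,|z|^2).
\end{equation}

\subsection{The stiffness of the contact set}
\begin{lemma}\label{lem:beta}
There is a radial function $\beta$, with $0\leq\beta(q)\leq|q|/\alpha$, such that
\begin{align}
\EQ\vphi_B(x)&=\int_B\cos(q\cdot x)\,\beta(q)\,dS(q),\label{eq:mean}\\
\beta(q')&\leq(2+|q'|/|q|)^2\,\beta(q)\qquad\mbox{ for }q\neq0,\label{eq:doubling}\\
\beta(q)&\geq c\,\EQ\big[1/(G_r*p)\big]\qquad\mbox{ if }|q|r\geq1/4.\label{eq:stiff}
\end{align}
\end{lemma}

\noindent{\bf Proof. Step 1:} Let $\tau$ be the time of Lemma \ref{lem:basic} (iii) for $x=0$, and set
$$k(q)=|q|\,\EE\EX e^{iq\cdot X_\tau},\qquad\beta=k/\alpha .$$
These functions are real and radial by isotropy. With $\ell$ and $h$ as in (\ref{eq:CM}), formula (\ref{eq:stop}) gives
\begin{equation}\label{eq:subgrad}
u[\vphi+th](0)\geq u[\vphi](0)+t\,\EX h(X_\tau)\qquad\mbox{ for all }t\in\RR .
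\end{equation}
By (\ref{eq:CM}), the expectation of the left side is differentiable at $t=0$. Hence $\EE[u\ell]=\EE\EX h(X_\tau)$. Taking $\ell=\vphi_B(x)$ and using stationarity,
$$\EE[u(y)\vphi_B(x)]=\int_B\cos(q\cdot(x-y))\,\frac{k(q)}{|q|}\,dS(q).$$
Applying $L$ in the variable $y$ yields (\ref{eq:mean}).
\medskip

\noindent{\bf Step 2:} We identify $f\in L^2(\PP)$ with a stationary field and call $S_f$ its spectral measure. The semigroup $f\mapsto\EX[e^{iq\cdot X_t}f(X_t)]$ is $e^{-tL_q}$, where $L_q$ is the self-adjoint multiplier $|\xi+q|$. Its quadratic form is
$$D_q(f)=\int|\xi+q|\,dS_f(\xi)=\frac12\int\EE\big|e^{iq\cdot z}f(z)-f(0)\big|^2\nu(z)\,dz .$$
Let $\tau_\lambda$ be the first ring of an independent Poisson clock of rate $\lambda$ at which $X\in K$. Put $f_q=\EX[e^{iq\cdot X_{\tau_\lambda}};\tau_\lambda<\infty]$. The Markov property at the first ring gives $f_q=\lambda(\lambda+L_q)^{-1}(1_\Con+1_{\Con^c}f_q)$, that is,
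$$L_qf_q=\lambda1_\Con(1-f_q).$$
So $f_q$ minimizes the convex functional $D_q(f)+\lambda\EE[1_\Con|1-f|^2]$, and the minimum is
$$k_\lambda(q)=\lambda\EE[1_\Con(1-f_q)]=\EE L_qf_q=|q|\,\EE f_q .$$
With nested clocks, $\tau_\lambda\downarrow\tau$ as $\lambda\to\infty$. By right continuity $k_\lambda\to k$, and so $k\geq0$.

Since $|f_q|,|f_{q'}|\leq1$, the competitor $f_qf_{q'}$ and Minkowski's inequality give
$$k_\lambda(q+q')^{1/2}\leq k_\lambda(q)^{1/2}+k_\lambda(q')^{1/2}.$$
For integers $m\geq2$, every vector of length at most $m|q|$ is a sum of $m$ vectors of length $|q|$. This proves (\ref{eq:doubling}).
\medskip

\noindent{\bf Step 3:} Let $b\in L^2(\PP)$ be nonnegative and vanish outside $\Con$. Writing $b=bf_{q'}+b(1-f_{q'})$, we find
$$\EE b\leq k_\lambda(q')^{1/2}\Big(\int\frac{dS_b(\xi)}{|\xi+q'|}\Big)^{1/2}+\Big(\frac{|q'|}\lambda\,\EE b^2\Big)^{1/2}.$$
We let $\lambda\to\infty$ and average over $q'$ with density $\gamma_{1/r}$. The average of $|\xi+q'|^{-1}$ is the Fourier transform of $G_r$, and by (\ref{eq:doubling}) the average of $k(q')$ is at most $Ck(q)$. The Cauchy--Schwarz inequality gives
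$$(\EE b)^2\leq Ck(q)\,\EE[b\,(G_r*b)].$$
We choose $b=pg$ with $g=1/(\delta+G_r*p)$. From $2g(0)g(z)\leq g(0)^2+g(z)^2$ and stationarity,
$$\EE[b\,(G_r*b)]\leq\EE[p\,g^2\,(G_r*p)]\leq\EE b .$$
Thus $\EE b\leq Ck(q)$, and (\ref{eq:stiff}) follows as $\delta\to0$. \qed

\subsection{The entropy of the pressure}
Fix $r>0$. Under $Q$, let $Y$ be independent of $\vphi$ with density $\gamma_r$. Given $(\vphi,Y)$, let $Z$ have density $\gamma_r(Y-z)p(z)/p_r(Y)$. The joint density with respect to $d\PP\,dy\,dz$ is
$$\alpha^{-1}\,p(0)\,p(z)\,\gamma_r(y)\,\gamma_r(y-z)/p_r(y).$$
By stationarity, the points $0$ and $Z$ can therefore be exchanged:
\begin{equation}\label{eq:exch}
\big(\vphi(Z+\cdot),\,Y-Z,\,-Z\big)\ \mbox{ has the same law as }\ (\vphi,Y,Z).
\end{equation}
In particular $Y-Z$ has density $\gamma_r$. The conditional mean of $Z-Y$ given $(\vphi,Y)$ is $s(Y)$, where $s=r^2\na\log p_r$. So for every stationary vector field $b$ with $\EQ|b(Y)|^2<\infty$,
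\begin{equation}\label{eq:ibp}
-\EQ[Y\cdot b(Y)]=\EQ[(Z-Y)\cdot b(Y)]=\EQ[s(Y)\cdot b(Y)].
\end{equation}
Define $\iota(r)=\EQ|s(Y)|^2/(nr^2)$. Expanding $|Z|^2=|Y+(Z-Y)|^2$ and using (\ref{eq:ibp}) with $b=s$, we get
\begin{equation}\label{eq:mmse}
\EQ|Z|^2=2nr^2\,(1-\iota(r)),\qquad\mbox{so}\qquad0\leq\iota\leq1 .
\end{equation}
Next we introduce
$$\mathcal E(r)=\EQ\log p_r(Y)=\alpha^{-1}\EE[p_r\log p_r],\qquad w(r)=\big(e^{\mathcal E(r)}/\theta\big)^{1/n}.$$
The entropy is finite. By Jensen's inequality $e^{\mathcal E(r)}\leq\EE p_r^2/\alpha\leq\theta$, so $0<w\leq1$. Since $\pa_rp_r=r\Delta p_r$, an integration by parts (first with $p_r+\delta$ in place of $p_r$) gives $r\mathcal E'(r)=-n\iota(r)$ for almost every $r$, with $\mathcal E$ locally Lipschitz. These are stationary versions of the familiar relations between entropy, Fisher information and estimation error \cite{GSV}.

Let $\iota_j$ be the average of $\iota$ over $[2^j,2^{j+1}]$ for the measure $dr/r$. Set $w_j=w(2^j)$ and $a_j=2^jw_j$. Then
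\begin{equation}\label{eq:rec}
w_{j+1}=2^{-\iota_j}w_j,\qquad a_{j+1}=2^{1-\iota_j}a_j .
\end{equation}
One may think of $a_j$ as the radius of a ball whose volume is that of the contact set within distance $2^j$ of a typical contact point. The curvature of the mean summit is measured by
$$d_j=\int_{O_j}|q|^2\beta\,dS,\qquad\kappa_j=\sum_{i\geq j}d_i .$$

\begin{lemma}\label{lem:three}
Let $\iota_*=1/(100n)$. For every $j\in\ZZ$:

(i) $\ \sigma_j^2\leq C\theta\,a_jd_j$;

(ii) $\ 2^jd_j\leq C\sqrt{\iota_j}\,\sigma_j$ if $\iota_j\leq\iota_*$;

(iii) $\ (1-\iota_j)\,2^j\kappa_j\leq C\sigma$.
\end{lemma}

\noindent{\bf Proof:} (i) Let $r=2^j$, and let $p^*$ be the supremum of the averages of $p$ over balls centered at $0$. Wiener's maximal inequality $\EE(p^*)^2\leq C\,\EE p^2$ gives $\EQ p^*\leq C\theta$. Splitting the integral at $|z|=\rho$, as in \cite{He}, we have $G_r*p\leq C\rho\,p^*+C\rho^{1-n}r^np_r$. The best $\rho$ yields
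$$G_r*p\leq Cr\,(p^*)^{1-1/n}\,p_r^{1/n}.$$
The function $\log p_r(y)+|y|^2/2r^2$ is convex, being the logarithm of a Laplace transform. Hence $\EQ\log p_r(0)\leq\mathcal E(r)+n/2$. For $q\in O_j$, (\ref{eq:stiff}) and Jensen's inequality now give
$$\beta(q)\geq c\exp\big(-\EQ\log(G_r*p)\big)\geq\frac{c}{r\,\theta^{1-1/n}e^{\mathcal E(r)/n}}=\frac c{\theta a_j}.$$
Integration against $|q|^2dS$ proves (i).

For the other two parts, we choose $r\in[2^j,2^{j+1}]$ with $\iota(r)\leq\iota_j$. Note that $1/4<|q|r\leq1$ on $O_j$.
\medskip

(ii) We use (\ref{eq:ibp}) with $b=\na\vphi_{O_j}$. By (\ref{eq:mean}), the left side equals
$$r^2\int_{O_j}|q|^2e^{-r^2|q|^2/2}\beta\,dS\geq e^{-1/2}r^2d_j .$$
At every point, the $Q$-mean of $b$ has length at most $\int_{O_j}|q|\beta\,dS\leq4rd_j$. Its total variance is at most $\sigma_j^2$, by Lemma \ref{lem:convex} (iii). Therefore
$$e^{-1/2}\,rd_j\leq\sqrt{n\iota_j}\,(4rd_j+\sigma_j).$$
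Since $4\sqrt{n\iota_j}\leq2/5<e^{-1/2}$, the first term on the right can be absorbed.
\medskip

(iii) Let $B=\{|q|\leq2^{-j-1}\}$, and write $\vphi_B=f+\widetilde f$ with $f=\EQ\vphi_B$. Lemma \ref{lem:convex} (iii) gives $\EQ|\na^i\widetilde f(x)|^2\leq r^{2-2i}\sigma^2$ for all $x$ and all $i\geq1$. Applying Sobolev's inequality on cubes of side $r$ and summing, we obtain
\begin{equation}\label{eq:sob}
\EQ\sup_z\,(1+|z|/r)^{-2n}\,|\na\widetilde f(z)|^2\leq C\sigma^2 .
\end{equation}
Put $D=|Z|/r$ and $\mu=\EQ\min(1,D^2)>0$. Both $Y$ and $Y-Z$ have density $\gamma_r$, so each moment of $D$ is bounded by a constant. H\"older's inequality then gives
\begin{equation}\label{eq:holder}
\EQ\big[D^2(1+D)^{2n}\big]\leq\EQ\big[\min(1,D^2)^{2/3}(1+D)^{2n+2}\big]\leq C\mu^{2/3}.
\end{equation}
By (\ref{eq:mean}) and (\ref{eq:sphere}), $f(0)-f(z)\geq c\,\kappa_j\min(r^2,|z|^2)$. By (\ref{eq:exch}), $\EQ\vphi_B(Z)=\EQ\vphi_B(0)$. Hence, using (\ref{eq:sob}) and (\ref{eq:holder}),
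$$c\,\kappa_jr^2\mu\leq\EQ[f(0)-f(Z)]=\EQ[\widetilde f(Z)-\widetilde f(0)]\leq Cr\sigma\mu^{1/3}.$$
So $r\kappa_j\mu^{2/3}\leq C\sigma$. Finally, $1-\iota_j\leq1-\iota(r)\leq C\mu^{2/3}$ by (\ref{eq:mmse}) and (\ref{eq:holder}). \qed

\subsection{Summation over the octaves}
On $[0,1]$ we have $1-2^{-x}\geq x/2$. So (\ref{eq:rec}) gives
\begin{equation}\label{eq:budget}
\sum_j\iota_jw_j\leq2\sum_j(w_j-w_{j+1})\leq2 .
\end{equation}
Let $I=\{j\,;\,\iota_j>\iota_*\}$. For $j\notin I$, parts (i) and (ii) of Lemma \ref{lem:three} give $\sigma_j^2\leq C\theta^2\iota_jw_j^2$. By (\ref{eq:budget}),
\begin{equation}\label{eq:quiet}
\sum_{j\notin I}\sigma_j^2\leq C\theta^2 .
\end{equation}

Inequality (\ref{eq:budget}) also gives $\sum_{j\in I}w_j\leq C$. As $w_j$ is positive and nonincreasing, $I$ is bounded below. For $j\in I$, let $a_j^-$ be the value of $a$ at the preceding element of $I$, or $0$ if there is none. Then
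$$\sum_{j\in I}a_jd_j=\sum_{j\in I}(a_j-a_j^-)\sum_{i\in I,\ i\geq j}d_i\leq\sum_{j\in I}(a_j-a_j^-)\,\kappa_{j-1}.$$
If $j-1\in I$, then $a_j-a_j^-=(2^{1-\iota_{j-1}}-1)a_{j-1}\leq(1-\iota_{j-1})a_{j-1}$. If $j-1\notin I$, then $a_j-a_j^-\leq2a_{j-1}\leq4(1-\iota_{j-1})a_{j-1}$. In both cases, Lemma \ref{lem:three} (iii) yields
$$(a_j-a_j^-)\,\kappa_{j-1}\leq C\sigma w_{j-1}\leq2C\sigma w_j .$$
With Lemma \ref{lem:three} (i) we get $\sum_{j\in I}\sigma_j^2\leq C\theta\sigma$. Adding (\ref{eq:quiet}), we find $\sigma^2\leq C\theta^2+C\theta\sigma$, and so $\sigma\leq C\theta$. \qed

\section{Proof of Proposition \ref{prop:up}}\label{sec:up}
The measure $Q$ is invariant under $\vphi\mapsto\vphi(-\,\cdot)$, so $\EQ\na\vphi=0$. Lemma \ref{lem:convex} (iii) and Lemma \ref{lem:basic} (ii) then give
\begin{equation}\label{eq:slope}
\EE\big[p\,|\na u|^2\big]=\alpha\,\EQ|\na\vphi|^2\leq\alpha\sigma^2 .
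\end{equation}
Let $\Ri=\na L^{-1}$ be the Riesz transform. It is bounded on $L^m(\RR^n)$ for $1<m<\infty$, and $\Ri^*\Ri=I$. The field $\na u$ is the Riesz transform of $p$, in the following sense (see Appendix \ref{app:loc}).

\begin{lemma}\label{lem:loc}
Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $B_1$ and supported in $B_2$, and let $\chi_\rho=\chi(\cdot/\rho)$. For $2\leq m<\infty$,
$$\Ri(\chi_\rho p)=\chi_\rho\na u+\alpha\Ri\chi_\rho+e_\rho,\qquad\EE\|e_\rho\|_m^m=o(\rho^n)\ \mbox{ as }\rho\to\infty .$$
In particular $\EE|\na u|^m\leq C(n,m)\,\EE p^m$.
\end{lemma}

The usual Calder\'on--Zygmund bound controls $p$ by the values of $\na u$ everywhere, whereas (\ref{eq:slope}) only sees the contact set. The next lemma fills this gap. Its proof adapts the combination of a variational argument and a maximum principle introduced by V.~Eiderman, F.~Nazarov and A.~Volberg \cite{ENV}.

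\begin{lemma}\label{lem:riesz}
Let $f\geq0$ be bounded with compact support, and let $J=\int f\,|\Ri f|^2$. For all $\lambda>0$,
$$\int f^4\leq C\lambda\int f^2+CJ^{1/2}\Big(\int f^5\Big)^{1/2}+C\Big(\frac J\lambda\Big)^{1/4}\Big(\int f^5\Big)^{3/4}.$$
\end{lemma}

\noindent{\bf Proof:} Let $\Ri_\delta=\Ri(1+\delta L)^{-1}$ and $J_\delta(g)=\int g|\Ri_\delta g|^2$. For $1<m<\infty$, the operators $\Ri_\delta$ are bounded on $L^m$ uniformly in $\delta>0$, and they converge strongly to $\Ri$ as $\delta\to0$. Both $\Ri_\delta$ and $\Ri_\delta^*$ map $L^m$ into $W^{1,m}$.

It follows that $J_\delta$ is weak-$*$ continuous on $\{0\leq g\leq f\}$. On this set, $J_\delta(g)+\lambda\int(f-g)$ therefore has a minimizer $g$, and
\begin{equation}\label{eq:min}
J_\delta(g)+\lambda\|f-g\|_1\leq J_\delta(f).
\end{equation}
Set $V=\Ri_\delta g$ and $U=\Ri_\delta^*(gV)$. These functions are continuous and vanish at infinity. The variations $g(1-t1_E)$, with $t\downarrow0$, show that
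\begin{equation}\label{eq:EL}
|V|^2+2U\leq\lambda
\end{equation}
almost everywhere on $\{g>0\}$. By continuity, this holds on the support of the measure $g\,dx$.

We claim that (\ref{eq:EL}) holds everywhere. Since $L^2=-\Delta$, we have
$$(L-\delta\Delta)V=\na g,\qquad(L-\delta\Delta)U=-{\rm div}(gV).$$
For $e\in\RR^n$, the continuous function $2e\cdot V-|e|^2+2U$ is thus annihilated by $L-\delta\Delta$ outside the support of $g$. It is at most $\lambda$ on that support and at infinity. The maximum principle, applied to its mollifications, shows that it is at most $\lambda$ everywhere. Taking the supremum over $e$ proves the claim.

Distinguishing the cases $|V|^2\leq2\lambda$ and $|V|^2>2\lambda$, we deduce $|V|^4\leq2\lambda|V|^2+16U^2$. Moreover,
$$\int U^2\leq\int g^2|V|^2\leq J_\delta(g)^{1/2}\Big(\int g^3|V|^2\Big)^{1/2}\leq CJ_\delta(f)^{1/2}\Big(\int f^5\Big)^{1/2},$$
and $\int|V|^2\leq\int f^2$. By (\ref{eq:min}) and H\"older's inequality,
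$$\int|\Ri_\delta(f-g)|^4\leq C\int(f-g)^4\leq C\Big(\frac{J_\delta(f)}\lambda\Big)^{1/4}\Big(\int f^5\Big)^{3/4}.$$
These estimates bound $\int|\Ri_\delta f|^4$. We let $\delta\to0$ and use $\|f\|_4\leq C\|\Ri f\|_4$. \qed

\noindent{\bf Proof of Proposition \ref{prop:up}:} We apply Lemma \ref{lem:riesz} to $f=\chi_\rho p$ and write $\omega=\alpha+\sigma$. Lemma \ref{lem:loc} with $m=3$, together with (\ref{eq:slope}), gives $\EE J\leq C\rho^n\alpha\omega^2+o(\rho^n)$. We take expectations, use H\"older's inequality, divide by $\rho^n$ and let $\rho\to\infty$:
$$\EE p^4\leq C\lambda\,\EE p^2+C(\alpha\omega^2)^{1/2}(\EE p^5)^{1/2}+C(\alpha\omega^2/\lambda)^{1/4}(\EE p^5)^{3/4}.$$
We now insert $\alpha=A\bar p$ and Lemma \ref{lem:convex} (ii), and choose $\lambda=\omega\bar p$. The factor $A\bar p^{\,4}$ cancels, leaving $1\leq C\,\omega/\bar p+C(\omega/\bar p)^{1/4}$. Hence $\bar p\leq C\omega$. \qed

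\section{Proof of Theorem \ref{thm:2}}\label{sec:limits}
\subsection{Persson's formula}
By homogeneity we may take $\sigma=1$. Since $A$ is monotone, it is enough to treat a fixed $\alpha$. Let $\eta=\max_j\sigma_j^2$, and set
$$\xi(y)=y^{-1}(\vphi-e^{-yL}\vphi)(0),\qquad\xi(0)=L\vphi(0).$$
On $\Con$ we have $\alpha+\xi(y)\geq0$, by the choice $\tau=y$ in (\ref{eq:stop}). We also have $0\leq p\leq\alpha+\xi(0)$ there, by (\ref{eq:p}).

The inequality $|(1-e^{-t})/t-1_{\{t\leq1\}}|\leq\min(t,1/t)$, summed over the octaves, gives
$$\EE\big|\xi(y)-L\vphi_{\{|q|\leq1/y\}}(0)\big|^2\leq C\eta .$$
The process $y\mapsto L\vphi_{\{|q|\leq1/y\}}(0)$ has independent increments, and its variance has jumps of size at most $\eta$. For fixed $m$, we can therefore choose $y_1>\dots>y_m=0$ such that $(\xi(y_i))_i$ converges in law to $(\mathsf B_{i/m})_i$ as $\eta\to0$. Here $\mathsf B$ is a standard Brownian motion.

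Let $E=\{\alpha+\xi(y_i)\geq0\mbox{ for all }i\}$ and $\widehat p=(\alpha+\xi(0))1_E$. Then $\Con\subset E$ and $p\leq\widehat p$. Letting $\eta\to0$ and then $m\to\infty$, we find
$$\PP(E)\to{\rm Prob}\big(\min_{[0,1]}\mathsf B\geq-\alpha\big)={\rm erf}(\alpha/\sqrt2),\qquad\EE\widehat p\to\alpha .$$
The second limit holds because $\alpha+\mathsf B$, stopped at $0$, is a martingale. But $\EE p=\alpha$ exactly, so $\EE(\widehat p-p)\to0$. For every $\delta>0$,
$$\PP(E\setminus\Con)\leq\PP\big(0\leq\alpha+\xi(0)\leq\delta\big)+\delta^{-1}\EE(\widehat p-p)\leq\delta+\delta^{-1}\EE(\widehat p-p).$$
Thus $\PP(\Con)$ and $\PP(E)$ have the same limit. \qed

\subsection{The formula of Bush, Gibson and Thomas}
In this subsection $S$ is fixed, $\alpha\to0$, and the constants may depend on $S$. By Theorem \ref{thm:1}, $c\leq\bar p\leq C$. We show that, given $\Con$, the law of $p^2$ becomes exponential.
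\medskip

\noindent{\bf Step 1: Hertz's problem.} Let $b_n=\sqrt\pi\,\Gamma(\frac{n+1}2)/\Gamma(\frac n2)$ and $\pi_a=b_n^{-1}(a^2-|x|^2)_+^{1/2}$. Then $L\pi_a=1$ in $B_a$ \cite{Ge}, and clearly $L\pi_a<0$ outside. The radial $C^1$ function $G*\pi_a$ satisfies $-\Delta(G*\pi_a)=L\pi_a$. From $G=\frac12\pi^{-(n+1)/2}\Gamma(\frac{n-1}2)|x|^{1-n}$ we compute $G*\pi_a(0)=a^2/(2(n-1))$.

Consequently, the solution vanishing at infinity above the obstacle $\delta-|x-x_0|^2/2n$ has pressure
\begin{equation}\label{eq:hertz}
b_n^{-1}\big(2(n-1)\delta-|x-x_0|^2\big)_+^{1/2},
\end{equation}
and its contact set is $\{|x-x_0|^2\leq2(n-1)\delta\}$. This is also true for $\delta\leq0$.
\medskip

\noindent{\bf Step 2: The surface seen from a contact point.} Write $\vphi=f+\widetilde f$ with $f=\EQ\vphi$, and let $\kappa=-\Delta f(0)$. If $\beta_1$ is the value of $\beta$ on the unit sphere, (\ref{eq:doubling}) gives $c\min(1,|q|^2)\beta_1\leq\beta(q)\leq C(1+|q|^2)\beta_1$. By (\ref{eq:mean}) and (\ref{eq:sphere}),
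\begin{equation}\label{eq:summit}
\|\na^if\|_\infty\leq C_i\kappa,\qquad\na^2f(0)=-\frac\kappa nI,\qquad f(0)-f(x)\geq c\kappa\min(1,|x|^2).
\end{equation}

We claim that $\kappa\to\infty$. The covariance of $u$ is maximal at the origin, so $\EE[uLu]\geq0$ and $f(0)=\EE[pu]/\alpha\geq\EE u$. Moreover $\EE|\na u|^2\leq C\,\EE p^2\leq C\alpha$. For any fixed points $x_1,\dots,x_m$, it follows that $\EE u\geq\EE\max_i\vphi(x_i)-o(1)$. By isotropy, the covariance of $\vphi$ and its derivatives tend to zero at infinity, so this expected maximum can be made arbitrarily large. Hence $f(0)\to\infty$, and the claim follows from (\ref{eq:summit}).

We rescale by setting
$$U(x)=\kappa\big(u(x/\kappa)-\vphi(0)\big),\quad\Phi(x)=\kappa\big(\vphi(x/\kappa)-\vphi(0)\big),\quad\Pi(x)=p(x/\kappa),$$
so that $\Pi=\alpha+LU$. Let
$$M=\sup_z\sum_{i=1}^3\frac{|\na^i\widetilde f(z)|}{(1+|z|)^n}+\int\frac{|\na U|^{n+1}+\Pi^{n+1}}{(1+|x|)^{n+1}}\,dx .$$
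By H\"older's inequality and Lemmas \ref{lem:loc} and \ref{lem:convex} (ii),
$$\EQ\big(|\na u(x)|^{n+1}+p(x)^{n+1}\big)\leq C\,\EE p^{n+2}/\alpha\leq C .$$
Arguing as for (\ref{eq:sob}), we conclude that $\EQ M\leq C$. Lemma \ref{lem:convex} (ii) also gives $\PP(E\,|\,\Con)\leq\delta+Q(E)/\delta$ for every event $E$ and every $\delta>0$. So $M$ is tight under $\PP(\cdot\,|\,\Con)$.
\medskip

\noindent{\bf Step 3: Raising the summit.} Let $\ell=-\Delta\vphi(0)/\sigma^2$ and $h(x)=\EE[\ell\vphi(x)]$. Then $h(0)=1$, $|h|\leq1$ and $h\to0$ at infinity. Put $c_*=2(n-1)/b_n^2$. We claim that for fixed $t\in\RR$ and $M_0$,
\begin{equation}\label{eq:raise}
p[\vphi+th/\kappa](0)^2=\big(p[\vphi](0)^2+c_*t\big)_++o(1)\quad\mbox{ uniformly on }\Con\cap\{M\leq M_0\}.
\end{equation}

Consider any sequence of surfaces in these sets, with $\alpha\to0$. Let $U^t,\Phi^t,\Pi^t$ be the rescaled functions for $\vphi+th/\kappa$, with the same constant $\vphi(0)$ subtracted. Then $|U^t-U|\leq|t|$ and $|\Phi^t-\Phi|\leq|t|$. Along a subsequence, (\ref{eq:summit}) gives
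$$\Phi\to\Phi_\infty=\xi\cdot x-|x|^2/2n,\qquad\Phi^t\to\Phi_\infty+t\qquad\mbox{ in }C^3_{\rm loc},$$
for some $\xi\in\RR^n$. Since $U(0)=0$, Morrey's inequality and (\ref{eq:summit}) give
$$|U|\leq C(M_0)(1+|x|)^{3/2},\qquad\Phi\leq-c\min(\kappa^2,|x|^2)+M_0|x|(1+|x|/\kappa)^n .$$
So there is $R_0=R_0(M_0,t)$ such that, for every $R$, the contact sets of $U$ and $U^t$ eventually avoid $\{R_0\leq|x|\leq R\kappa\}$.

We apply (\ref{eq:subgrad}) at the point $x/\kappa$, once from each of the two obstacles. The Cauchy process started at $x$ hits $B_{R_0}$ with probability at most $(R_0/|x|)^{n-1}$, because $LG\geq0$. Hence
\begin{equation}\label{eq:far}
|U^t-U|(x)\leq|t|\,(R_0/|x|)^{n-1}+|t|\sup_{|z|\geq R}|h(z)| .
\end{equation}

The $y$-derivative of $e^{-yL}U-\alpha y$ is $-e^{-yL}\Pi$, which is $O(y^{-n/(n+1)})$ on bounded sets. The extensions of $U$, and therefore of $U^t$, are thus locally bounded. By (\ref{eq:reg}), the functions $U,U^t,\Pi,\Pi^t$ converge locally uniformly along a subsequence. The limits $\Pi_\infty$ and $\Pi^t_\infty$ have compact support.

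The bound on $M$ allows us to pass to the limit in $L\na U=\na\Pi$. A function annihilated by $L$ and integrable against $(1+|x|)^{-n-1}$ is constant \cite{Fa}. So $U_\infty-G*\Pi_\infty$ is affine. In the same way, using (\ref{eq:far}), $U_\infty^t-U_\infty=G*(\Pi^t_\infty-\Pi_\infty)$.

Subtracting the affine function and completing the square, we find $\delta$ and $x_0$ such that $G*\Pi_\infty$ and $G*\Pi^t_\infty$ solve the problem of Step 1 with parameters $(\delta,x_0)$ and $(\delta+t,x_0)$. The origin is a contact point for the first. Formula (\ref{eq:hertz}) now gives $\Pi^t_\infty(0)^2=(\Pi_\infty(0)^2+c_*t)_+$, which proves (\ref{eq:raise}).
\medskip

\noindent{\bf Step 4: Conclusion.} On $\{M\leq M_0\}$ we have $\ell/\kappa\to1/\sigma^2$ uniformly. By (\ref{eq:CM}), translation by $th/\kappa$ therefore multiplies the probability of any subset of $\{M\leq M_0\}$ by $e^{-t/\sigma^2}+o(1)$.

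Let $0<\delta<c_*t$. By (\ref{eq:raise}), this translation eventually sends $\Con\cap\{M\leq M_0\}$ into $\{p^2\geq c_*t-\delta\}\subset\Con$. The opposite translation eventually sends $\{p^2\geq c_*t+\delta,\ M\leq M_0\}$ into $\Con$. Dividing by $A(\alpha)$ and using the tightness of $M$, we obtain
$$\limsup_{\alpha\to0}\PP(p^2\geq c_*t+\delta\,|\,\Con)\leq e^{-t/\sigma^2}\leq\liminf_{\alpha\to0}\PP(p^2\geq c_*t-\delta\,|\,\Con).$$
Given $\Con$, the variable $p^2$ thus converges in law to an exponential variable with mean $c_*\sigma^2$. As $\EE[p^2|\,\Con]\leq C$, it follows that
$$\frac\alpha{A(\alpha)}=\EE[p\,|\,\Con]\longrightarrow\frac{\sqrt{\pi c_*}}2\,\sigma=\sqrt{\frac{n-1}2}\;\frac{\Gamma(\frac n2)}{\Gamma(\frac{n+1}2)}\,\sigma .$$
\qed

\appendix
\section{Proof of Lemma \ref{lem:basic}}\label{app:basic}
Here the constants may depend on $\alpha$. The probability that $\sup_{t\leq T}|X_t|>R$ is at most $CT/R$. Summing over dyadic $T$ shows that $\Xi=\sup_t\Lambda(X_t)/\sqrt{1+t}$ is square integrable. Since $\Lambda(x+z)\leq\Lambda(x)+\Lambda(z)$, every stopping time satisfies
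\begin{equation}\label{eq:growth}
\EX\sup_{t\leq\tau}\Lambda(x+X_t)\leq\Lambda(x)+C(1+\EX\tau)^{1/2}.
\end{equation}
A time that does at least as well as $\tau=0$ in (\ref{eq:stop}) therefore has $\EX\tau\leq CN^2\Lambda(x)$. Using such times at nearby points, we see that $u$ is locally Lipschitz, with $|u|+|\na u|\leq CN^2\Lambda$. On each set $\{N\leq N_0\}$, $u(x)$ is a supremum of functions of $\vphi$ that are continuous for locally uniform convergence. So it is measurable.

The positive part of the gain has an integrable supremum, and the gain tends to $-\infty$. By the theory of optimal stopping \cite[Chapter I]{PS}, $u(x+X_t)-\alpha t$ is then a supermartingale, and a martingale until $x+X$ enters $K$. Thus $p$ is a nonnegative measure supported in $K$. The extension $W$ satisfies $-\Delta W=2p\otimes\delta_{y=0}$, so (\ref{eq:reg}) applies. Hence $u\in C^{1,1/2}_{\rm loc}$ and $p$ is continuous.

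On $K$ the function $u-\vphi$ attains its minimum, which gives (ii). In particular $0\leq p\leq\alpha+|L\vphi|\leq CN\Lambda$.

Let now $u$ be any solution as in (i). By mollification and Dynkin's formula,
$$u(x+X_t)-\alpha t+\int_0^tp(x+X_s)\,ds$$
is a martingale. With (\ref{eq:growth}), this shows that $u$ is at least the supremum in (\ref{eq:stop}). The integral vanishes up to the time $\tau$ of (iii), so
$$u(x)=\EX\,u(x+X_{\tau\wedge T})-\alpha\,\EX(\tau\wedge T).$$
By (\ref{eq:growth}), $\EX(\tau\wedge T)$ is bounded, and we may let $T\to\infty$. Since $K$ is closed and $X$ is right continuous, $x+X_\tau\in K$. Thus $u(x)=\EX[\vphi(x+X_\tau)-\alpha\tau]$. This proves (iii) and uniqueness. \qed

\section{Proof of Lemma \ref{lem:loc}}\label{app:loc}
The product rule reads $L(\chi_\rho u)=\chi_\rho Lu+T_\rho$, where
$$T_\rho(x)=u(x)L\chi_\rho(x)-\int\big(\chi_\rho(x)-\chi_\rho(y)\big)\big(u(x)-u(y)\big)\,\nu(x-y)\,dy .$$
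Since $\Ri L=\na$, the formula of the lemma holds with $e_\rho=u\na\chi_\rho-\Ri T_\rho$.

By Lemma \ref{lem:basic} and stationarity, $\|u(x)\|_{L^m(\PP)}\leq C'$ and $\|u(x)-u(y)\|_{L^m(\PP)}\leq C'\min(1,|x-y|)$, with $C'$ depending on $S$, $\alpha$ and $m$. For $\rho\geq2$, Minkowski's inequality gives
$$\|T_\rho(x)\|_{L^m(\PP)}\leq C'\,\frac{\log\rho}\rho\,\Big(1+\frac{|x|}\rho\Big)^{-n-1}.$$
As $\Ri$ is bounded on $L^m$, we get $\EE\|e_\rho\|_m^m=o(\rho^n)$.

Finally, we take $L^m$ norms in the formula, divide by $\rho^{n/m}$ and let $\rho\to\infty$. This yields $\EE|\na u|^m\leq C(n,m)(\EE p^m+\alpha^m)$, and $\alpha^m\leq\EE p^m$ by Jensen's inequality. \qed

\end{document}
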